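\documentclass[leqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\av}{\mathsf{m}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spe}{\operatorname{Sp}_{\mathrm{ess}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
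\newcommand{\scal}{\operatorname{scal}}
\newcommand{\ch}{\operatorname{ch}}

\numberwithin{equation}{section}

\begin{document}

\title{Gaps in the Dirac Spectrum of Large Manifolds. The Even-Dimensional Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In odd dimensions, the argument of Vafa and Witten bounds every gap in the spectrum of the Dirac operator in terms of the size of the manifold. We settle the corresponding problem in even dimensions. In dimension $n=4k+2$ the bound holds, with a sharp constant: if a complete spin manifold has a $1$-Lipschitz map of odd degree to the unit sphere, then every closed interval of length $n$ meets the Dirac spectrum. In dimension $4k$ it fails on every spin manifold. There are arbitrarily large metrics whose Dirac spectrum approximates any given symmetric closed set containing $0$, on all coverings at once. In particular, a periodic metric on $\R^n$ can have a gap in its Dirac spectrum if and only if $4$ divides $n$. We also find all essential Dirac spectra of metrics on $\R^n$ that are larger than the Euclidean metric.
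\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the control of the gaps in the spectrum of the Dirac operator by the size of the underlying manifold. We show that such a control exists precisely in the dimensions that are not divisible by $4$.

Let $(M^n,g_0)$ be a closed Riemannian spin manifold. Vafa and Witten~\cite{VW} bounded the eigenvalue of a coupled Dirac operator that is closest to the origin, independently of the coupling. The metric enters their bound only through the Lipschitz constant of a map to the sphere, so the same bound serves for all metrics $g\geq g_0$. We refer to Atiyah~\cite{At} and Gromov~\cite[\S6]{Gr} for the geometric side of this theory, and to Herzlich~\cite{He} and B\"ar~\cite{Ba:rad} for sharp constants. When $n$ is odd the argument rests on spectral flow, and it gives much more. There is a constant $C$ such that
\begin{equation}\label{eq:intro-gap}
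 \dist(\lambda,\Sp D_g)\leq C\qquad\text{for all $\lambda\in\R$ and all $g\geq g_0$},
\end{equation}
where $\Sp D_g$ is the spectrum of the Dirac operator. Roe~\cite{Ro:part,Ro:CBMS} proved the noncompact counterpart. For instance, if $n$ is odd, then every metric on $\R^n$ that is larger than the Euclidean metric has $\Sp D_g=\R$.

When $n$ is even the index theorem takes the place of spectral flow, and one obtains~(\ref{eq:intro-gap}) for $\lambda=0$ only. The Landau levels of a magnetic field show that the other gaps cannot be bounded uniformly over all couplings. They say nothing about the Dirac operator $D_g$ itself. Does~(\ref{eq:intro-gap}) hold in even dimensions? To our knowledge this problem has remained open. So has its simplest noncompact form, which asks whether a periodic metric on $\R^4$ or $\R^6$ can have a gap in its Dirac spectrum.

The closest earlier result is due to Ann\'e, Carron and Post~\cite[Theorem~D]{ACP}. They consider the infinite cyclic covering defined by a hypersurface, and show that periodic metrics with many gaps exist exactly when the $\alpha$-invariant of the hypersurface vanishes. The obstruction, which they take from~\cite{Ro:part}, includes a mod~$2$ case in dimension $8k+2$, and by Floquet theory this case rules out gaps for periodic metrics on $\R^2$. For tori of dimension at least $4$ the obstruction vanishes, and their theorem gives no information on the universal covering. Dahl~\cite{Da} prescribed finitely many Dirac eigenvalues on a closed manifold, but his construction begins by shrinking the manifold. For the Laplacian on functions size is no obstacle to the opening of gaps (see~\cite{Po,ST}).

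The answer turns out to depend on $n$ modulo $4$. Suppose first that $n=4k+2$. We show that if $(M,g)$ is complete and $f:M\to\bS^n$ is a map of odd degree, constant outside a compact set, then
\begin{equation}\label{eq:intro-sharp}
 \dist(\lambda,\Sp D_g)\leq \frac n2\,\Lip f\qquad\text{for all $\lambda\in\R$}
\end{equation}
(Theorem~\ref{thm:gap}). The constant is attained on the round sphere, and on no other closed manifold. For closed $M$ the case $\lambda=0$ is B\"ar's inequality~\cite{Ba:rad}. The bound~(\ref{eq:intro-sharp}) is uniform over all couplings by real vector bundles of odd rank. Neither of the two parity assumptions can be dropped (Section~\ref{subsec:parity}).

Suppose now that $n=4k$. Then~(\ref{eq:intro-gap}) fails on every spin manifold. Given any closed set $F=-F\subset\R$ containing $0$, we construct metrics $g\geq g_0$ whose Dirac spectrum is as close as we please to $F$ in any bounded interval. The approximation holds on all coverings of $M$ simultaneously. If $M$ is noncompact, then the essential spectrum can be made equal to $F$ (Theorem~\ref{thm:flexible}).

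These two theorems have several consequences. The inequality~(\ref{eq:intro-gap}) holds if and only if $4$ does not divide $n$ (Theorem~\ref{thm:closed}). In dimension $4k+2$ every interval of large length $L$ contains at least $cL^n$ eigenvalues, with $c>0$ independent of the interval and of the metric $g\geq g_0$ (Theorem~\ref{thm:count}). Periodic metrics on $\R^n$ with a gap in the Dirac spectrum exist if and only if $4$ divides $n$ (Theorem~\ref{thm:periodic}). Finally, we obtain the full list of essential spectra of the metrics on $\R^n$ that are larger than the Euclidean metric (Theorem~\ref{thm:Rn}).

The proof of~(\ref{eq:intro-sharp}) follows Vafa and Witten in comparing the trivial connection with the connection of a pulled-back Bott bundle and its complement. In dimension $4k+2$ complex conjugation exchanges these two bundles, and it also exchanges the two chiralities. As a result, the parity of the index can be read off at every spectral level, and not only at $0$. Parity arguments of this kind are familiar from the theory of time-reversal invariant topological insulators (see~\cite{KM,DS,GT}).

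In dimension $4k$ there is no such symmetry, and we build a local deformation of the Euclidean metric that treats the two chiralities differently. It comes from the spectral flow of Berger spheres, which was computed by Hitchin~\cite{Hi} and B\"ar~\cite{Ba:harm} (see also Seeger~\cite{Se} for harmonic spinors on $\bS^{4k}$). We insert small copies of this deformation all over the manifold, in the way Lohkamp~\cite{Lo} did for negative Ricci curvature. This produces a manifold with cylindrical ends on which the Dirac operator has a large lower bound on \emph{negative} spinors. We then close the ends by caps that carry the desired eigenvalues, using results of Dahl~\cite{Da} and B\"ar--Dahl~\cite{BD}.

Here is the plan of the paper. Section~\ref{sec:prelim} collects notation and standard facts. Section~\ref{sec:flow} contains the parity argument. In Section~\ref{sec:Berger} we construct a cylinder with harmonic spinors of one chirality only, and in Section~\ref{sec:cores} we transplant it to Euclidean space. The lower bound on negative spinors is proved in Section~\ref{sec:punctured}, and the caps are constructed in Section~\ref{sec:caps}. The two main theorems are proved in Section~\ref{sec:main}, and their consequences are drawn in Section~\ref{sec:applications}.

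\section{Dirac Operators and Pairs of Idempotents}\label{sec:prelim}
This section fixes the notation and recalls the facts that we use without further comment. Our references for spin geometry are~\cite{Gi,LM}. Manifolds are connected and have dimension $n\geq2$.

\subsection{Dirac operators}
Let $\Delta$ be the complex spinor module of $\R^n$. Clifford multiplication $c(v)$ is skew-adjoint and $c(v)^2=-|v|^2$. For even $n$ the chirality operator $\gamma=i^{n/2}c(e_1)\cdots c(e_n)$ is a selfadjoint involution that anticommutes with each $c(v)$. Its eigenspaces $\Delta^\pm$ consist of the \emph{positive} and \emph{negative} spinors.

Given a Riemannian spin manifold $(M,g)$, we denote by $S$ its spinor bundle and by $D=D_g$ its Dirac operator. By a \emph{coefficient bundle} we mean a Hermitian vector bundle $W$ of positive rank with a Hermitian connection. We write $D_W$ for the coupled operator on $S\otimes W$. We call $W$ \emph{real} when it is the complexification of a Euclidean vector bundle with a metric connection.

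If $g$ is complete, then $D_W$ is essentially selfadjoint, and so
\begin{equation}\label{eq:dist}
 \dist(\lambda,\Sp D_W)=\inf\big\{\|(D_W-\lambda)\varphi\|;\ \varphi\in C^\infty_c(M,S\otimes W),\ \|\varphi\|=1\big\}.
\end{equation}
By the decomposition principle (see, e.g., \cite{Ba:hyp}), $\lambda$ lies in the essential spectrum $\Spe D_W$ if and only if, for each compact set, the same infimum taken over the spinors supported outside that set is zero. For even $n$ both spectra are symmetric about $0$, since $\gamma$ anticommutes with $D_W$.

\begin{lemma}\label{lem:J}
If $n\equiv 2 \pmod 4$, then $\Delta$ has an antiunitary operator $J$ that commutes with $c(v)$ for all $v\in\R^n$ and anticommutes with $\gamma$.
\end{lemma}
\begin{proof}
As $n$ is even, the complex Clifford algebra has only one irreducible module. Hence $\Delta$ is unitarily isomorphic to its conjugate, and this isomorphism is $J$. It anticommutes with $\gamma$ because $i^{n/2}$ is imaginary.
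\end{proof}

The operator $J$ commutes with the spin group. If $W$ is real, it therefore induces an antiunitary operator of $L^2(M,S\otimes W)$ that commutes with $D_W$ and anticommutes with $\gamma$. We denote this operator by $J$ as well.

\begin{lemma}\label{lem:IMS}
Let $(\chi_i)$ be a locally finite family of smooth real functions with $\sum\chi_i^2=1$. Then, for all $\lambda\in\R$ and $\varphi\in C_c^\infty(M,S)$,
\begin{equation*}
 \sum_i\|(D-\lambda)(\chi_i\varphi)\|^2=\|(D-\lambda)\varphi\|^2+\int_M\sum_i|d\chi_i|^2|\varphi|^2 .
\end{equation*}
\end{lemma}
\begin{proof}
We have $(D-\lambda)(\chi_i\varphi)=\chi_i(D-\lambda)\varphi+c(d\chi_i)\varphi$. The cross terms cancel, since $\sum\chi_id\chi_i=0$.
\end{proof}

\subsection{Cylindrical ends}
An \emph{invertible end} is an end isometric to $([0,\infty)\times\bS^{n-1},dt^2+h)$, where the Dirac operator of $h$ is invertible. Separation of variables gives a constant $C$ such that
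\begin{equation}\label{eq:end}
 \|\varphi\|\leq C\|D\varphi\|\qquad\text{for all $\varphi\in C_c^\infty\big((0,\infty)\times \bS^{n-1},S\big)$}.
\end{equation}
In particular, $0\notin\Spe D$ on a manifold that is the union of a compact set and finitely many invertible ends.

\subsection{The index of a pair of idempotents}
Let $Q'$ and $Q$ be bounded idempotents on a Hilbert space such that $Q'-Q$ is compact. Then $Q$ restricts to a Fredholm operator from the range of $Q'$ to the range of $Q$. We denote its index by $[Q':Q]$. The following properties are standard (see~\cite{ASS} for orthogonal projections).
\begin{enumerate}
\item[(P1)] The index is constant along norm-continuous paths of such pairs, and $[Q:Q]=0$.
\item[(P2)] If $Q'=\sum Q'_i$ and $Q=\sum Q_i$ are finite sums of mutually annihilating idempotents and each $Q_i'-Q_i$ is compact, then $[Q':Q]=\sum[Q'_i:Q_i]$.
\item[(P3)] The index is unchanged when both idempotents are conjugated by an antiunitary operator.
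\item[(P4)] If $Q'-Q$ is trace-class, then $[Q':Q]=\Tr(Q'-Q)$.
\end{enumerate}
The first three are properties of the Fredholm index. For the last one set $A=Q'-Q$. The trace formula for the index gives $[Q':Q]=\Tr(Q'AQ')+\Tr(QAQ)=\Tr(A(Q'+Q))$, and we have $A(Q'+Q)+(Q'+Q)A=2A$.

\section{Bott Unitaries and Spectral Flow Modulo $2$}\label{sec:flow}
We now attach a path of Dirac operators to a map to the sphere, and we show that the spectra along this path cover the real line when $4$ does not divide $n$.

For $x=(x_0,x')\in\R\times\R^n$ define an endomorphism of $\Delta$ by
\begin{equation*}
 \Gamma(x)=x_0+c(x')\quad\text{if $n$ is odd},\qquad \Gamma(x)=x_0\gamma+ic(x')\quad\text{if $n$ is even}.
\end{equation*}
In both cases $\Gamma$ is linear and $\Gamma(x)^*\Gamma(x)=|x|^2$. By~\cite{ABS} its restriction to the unit sphere $\bS^n$ represents the Bott element. Thus for odd $n$ it generates $K^1(\bS^n)$. For even $n$ it is a selfadjoint involution, and its $+1$-eigenbundle $E$ satisfies $\int_{\bS^n}\ch E=\pm1$.

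Throughout this section $(M,g)$ is a complete spin manifold, $W$ is a coefficient bundle, and $f:M\to\bS^n$ is a smooth map that is equal to $o=(1,0,\dots,0)$ outside a compact set. On $L^2(M,S\otimes W)\otimes\Delta$ we consider the unitary operators $U=1\otimes\Gamma(f)$ and $U_\infty=1\otimes\Gamma(o)$, and the selfadjoint operator
\begin{equation*}
 \cD=(D_W+K)\otimes1 .
\end{equation*}
Here $K=0$, with one exception that is needed only for Theorem~\ref{thm:count}. If $M$ is closed, $n\equiv2\pmod 4$ and $W$ is real, then $K$ may be any bounded selfadjoint operator that commutes with $J$ and anticommutes with $\gamma$.

In an orthonormal frame we have $[D_W\otimes 1,U]=\sum c(e_i)\otimes\Gamma(df(e_i))$. Choose the frame so that the numbers $|df(e_i)|$ are the singular values of $df$, and write $|df|_1$ for their sum. We obtain the pointwise estimate
\begin{equation}\label{eq:comm}
 \big|[D_W\otimes 1,U]\big|\leq|df|_1\leq n\Lip f,
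\end{equation}
which is the estimate used in~\cite{Ba:rad}. The path of Vafa and Witten is
\begin{equation*}
 \cD_t=(1-t)\cD+tU^*\cD U=\cD+tU^*[\cD,U],\qquad 0\leq t\leq1 .
\end{equation*}

\begin{lemma}\label{lem:compact}
\begin{enumerate}
\item For every $\phi\in C_0(\R)$ the operators $\phi(\cD_t)-\phi(\cD)$ and $\phi(\cD)(U-U_\infty)$ are compact.
\item Suppose that $\lambda\notin\Sp\cD_t$ for all $t\in[0,1]$. Then $\Pi_t(\lambda)=1_{(\lambda,\infty)}(\cD_t)$ is norm-continuous in $t$, and $\Pi_t(\lambda)-\Pi_0(\lambda)$ is compact.
\end{enumerate}
\end{lemma}
\begin{proof}
The operators $[\cD,U]$ and $U-U_\infty$ are bounded and compactly supported. By Rellich's theorem their products with a resolvent of $\cD_t$ are compact. This gives (1) for $\phi(x)=(x\pm i)^{-1}$, and these two functions generate $C_0(\R)$. For (2) we write
\begin{equation*}
 \Pi_t(\lambda)-\Pi_s(\lambda)=\frac1{2\pi}\int_{\R}\big((\cD_t-\lambda+iy)^{-1}-(\cD_s-\lambda+iy)^{-1}\big)\,dy .
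\end{equation*}
The integrand is compact and has norm at most $C|t-s|(1+y^2)^{-1}$.
\end{proof}

Assume now that $n$ is even. Then $\cD_0=\cD$ commutes with the involution $U_\infty$, and $\cD_{1/2}$ commutes with the involution $U$. All the operators $\cD_t$ anticommute with the chirality operator $\gamma$ of $S$. Let $\lambda\geq0$ lie outside $\Sp\cD_t$ for all $t\in[0,1]$, and set
\begin{equation*}
 P_t=1_{[-\lambda,\lambda]}(\cD_t)=\Pi_t(-\lambda)-\Pi_t(\lambda).
\end{equation*}
For signs $a,b\in\{+,-\}$ we define orthogonal projections and integers by
\begin{equation*}
 Q'_{ab}=P_{1/2}\,\frac{1+a\gamma}2\,\frac{1+bU}2,\qquad Q_{ab}=P_0\,\frac{1+a\gamma}2\,\frac{1+bU_\infty}2,\qquad d_{ab}=[Q'_{ab}:Q_{ab}].
\end{equation*}
The differences $Q'_{ab}-Q_{ab}$ are compact by Lemma~\ref{lem:compact}. The next lemma is a form of the relative index theorem of Gromov--Lawson~\cite{GL} and Roe~\cite{Ro:rel}. We give a proof because $\cD$ need not be Fredholm.

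\begin{lemma}\label{lem:relative}
We have $d_{++}-d_{-+}=\pm\rk W\cdot\deg f$.
\end{lemma}
\begin{proof}
Set $p=\frac12(1+U)$ and $p_\infty=\frac12(1+U_\infty)$. Up to a bounded odd term coming from $K$, the restriction of $\cD_{1/2}$ to the range of $p$ is the Dirac operator coupled with $W\otimes f^*E$. In the same way, the restriction of $\cD$ to the range of $p_\infty$ is the Dirac operator coupled with $W\otimes E_o$. If $M$ is closed, then $d_{++}-d_{-+}$ is the difference of their indices, since each nonzero eigenvalue contributes equally to both chiralities. By the Atiyah--Singer theorem this difference is
\begin{equation}\label{eq:AS}
 \int_M\hat A(M)\,\ch(W)\,f^*(\ch E-\rk E)=\pm\rk W\cdot\deg f .
\end{equation}

Let $M$ be noncompact, so that $K=0$. Let $\chi:\R\to\R$ be continuous and odd with $\chi(+\infty)=1$, and set $s=1-\chi^2$. Given an odd selfadjoint operator $T$, let $\chi^\pm$ and $s^\pm$ be the restrictions of $\chi(T)$ and $s(T)$ to the positive and negative spinors. As in~\cite{CM} we form the idempotents
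\begin{equation*}
 Q_\chi(T)=\begin{pmatrix}(s^+)^2&s^+(1+s^+)\chi^-\\ s^-\chi^+&1-(s^-)^2\end{pmatrix},\qquad Q_0=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\end{equation*}
Then
\begin{equation*}
 Q'=Q_0+\big(Q_\chi(\cD_{1/2})-Q_0\big)p\qquad\text{and}\qquad Q=Q_0+\big(Q_\chi(\cD)-Q_0\big)p_\infty
\end{equation*}
are idempotents too. The entries of $Q_\chi(T)-Q_0$ are given by functions in $C_0(\R)$, so $Q'-Q$ is compact by Lemma~\ref{lem:compact}. The admissible functions $\chi$ form a convex set. Hence $[Q':Q]$ does not depend on $\chi$, by (P1).

First choose $\chi$ so that, on $\Sp\cD\cup\Sp\cD_{1/2}$, it vanishes inside $[-\lambda,\lambda]$ and agrees with the sign function outside. Then $Q'=Q'_{++}+Q_0-Q'_{-+}$ and $Q=Q_{++}+Q_0-Q_{-+}$. By (P2) we get $[Q':Q]=d_{++}-d_{-+}$.

Next choose $\chi$ so that $\chi'$ is a Schwartz function with compactly supported Fourier transform. The functions $s^2$, $s\chi$ and $s^2\chi$ are then Schwartz functions whose Fourier transforms are supported in some interval $[-\rho,\rho]$. By finite propagation speed, $Q'-Q$ has a smooth kernel supported within distance $2\rho$ of the relatively compact set $\{f\neq o\}$. Thus it is trace-class, and (P4) gives
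\begin{equation*}
 [Q':Q]=\Tr\big(\gamma s(\cD_{1/2})^2p-\gamma s(\cD)^2p_\infty\big).
\end{equation*}
This trace depends only on the data in the $3\rho$-neighborhood of $\{f\neq o\}$. Take the double of a compact smooth domain containing that neighborhood, and extend the data to the double, with $f=o$ on the new part. On the double the trace is the difference of the two indices, by the McKean--Singer formula. It is therefore given by~(\ref{eq:AS}).
\end{proof}

\begin{definition}\label{def:admissible}
The pair $(f,W)$ is called admissible in each of the following two cases.
\begin{enumerate}
\item[(i)] $n$ is odd and $\deg f\neq0$.
\item[(ii)] $n\equiv2\pmod4$, the degree of $f$ is odd, and $W$ is real and has odd rank.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:filling}
Let $(f,W)$ be admissible. Then each $\lambda\in\R$ belongs to $\Sp\cD_t$ for some $t\in[0,1]$. Consequently,
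\begin{equation}\label{eq:filling}
 \dist(\lambda,\Sp\cD)\leq\min\{t,1-t\}\,\big\|[\cD,U]\big\|\leq\tfrac12\big\|[\cD,U]\big\| .
\end{equation}
\end{proposition}
\begin{proof}
The second assertion follows from the first, because $\cD_0$ and $\cD_1$ have the same spectrum. Suppose then that $\lambda\notin\Sp\cD_t$ for all $t$.

Let $n\equiv2\pmod4$. The spectra are symmetric, so we may assume that $\lambda\geq0$. By Lemma~\ref{lem:compact}, (P1) and (P2), we have
\begin{equation}\label{eq:sum}
 d_{++}+d_{+-}+d_{-+}+d_{--}=[P_{1/2}:P_0]=0 .
\end{equation}
The operator $J$ of Lemma~\ref{lem:J} anticommutes with $\gamma$ and with $ic(x')$, hence with $\Gamma(x)$. Thus the antiunitary operator $J\otimes J$ of $L^2(M,S\otimes W)\otimes\Delta$ anticommutes with $\gamma$, $U$ and $U_\infty$, and it commutes with every $\cD_t$. It therefore conjugates $Q'_{ab}$ to $Q'_{-a,-b}$ and $Q_{ab}$ to $Q_{-a,-b}$. By (P3) we get $d_{--}=d_{++}$ and $d_{+-}=d_{-+}$. Now~(\ref{eq:sum}) gives $d_{-+}=-d_{++}$, and Lemma~\ref{lem:relative} becomes
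\begin{equation*}
 \pm\rk W\cdot\deg f=2d_{++}.
\end{equation*}
This is impossible, since the left-hand side is odd.

Let $n$ be odd. Here the argument is the classical one of~\cite{VW,At}. Set $\Pi=\Pi_0(\lambda)$. Lemma~\ref{lem:compact} and (P1) give $[U^*\Pi U:\Pi]=0$, which says that the Toeplitz operator $\Pi U\Pi$ has index zero. The sign of $D_W-\lambda$ differs from $D_W(1+D_W^2)^{-1/2}$ by a locally compact operator. Hence it represents the $K$-homology class of $D_W$, and the Toeplitz index is the pairing of this class with $[U]\in K^1(M)$ (see~\cite[Chapters~8 and~10]{HR}). The class of $D_W$ is compatible with restriction to open sets, so the pairing can be computed on the double of a compact domain containing the support of $U-1$. By the odd index theorem~\cite{BaD} it is $\pm\rk W\cdot\deg f\neq0$, a contradiction.
\end{proof}

\section{Berger Spheres and Chiral Cylinders}\label{sec:Berger}
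From here to the end of Section~\ref{sec:caps} we assume that $n=4k\geq4$. Our first step is to construct a cylinder that has square-integrable harmonic spinors of positive chirality only.

Write $n-1=2m+1$, so that $m=2k-1$ is odd. The Berger metric $h_\ell$ on $\bS^{2m+1}$ is obtained from the round metric $h_1$ by multiplying the lengths of the Hopf fibers by $\ell>0$.

\begin{proposition}[Hitchin~\cite{Hi} for $m=1$; B\"ar~{\cite[Theorem~3.1]{Ba:harm}}]\label{prop:Berger}
Up to a common sign that depends on the orientation, the Dirac eigenvalues of $h_\ell$ fall into two families, with multiplicities independent of $\ell$. Those of the first family have absolute value $\frac{m\ell}2+\frac1\ell\big(a+\frac{m+1}2\big)$ with $a=0,1,2,\dots$. Those of the second family are
\begin{equation}\label{eq:Berger}
 (-1)^j\frac\ell2\pm\sqrt{b^2+4xy},\qquad b=q\Big(\ell-\frac1\ell\Big)+\frac{x-y}\ell,\quad q=\frac{m-1}2-j,
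\end{equation}
where $j$, $x$, $y$ are integers with $0\leq j\leq m-1$, $x\geq m-j$ and $y\geq j+1$.
\end{proposition}

\begin{remark}
The formula is usually written in terms of the nonnegative integers $a_1=x-m+j$ and $a_2=y-j-1$.
\end{remark}

\begin{lemma}\label{lem:crossing}
For $1\leq\ell\leq n+1$ the Dirac operator of $h_\ell$ is invertible unless $\ell=n$. For $\ell$ near $n$ its only eigenvalue near $0$ is $\pm\frac12(n-\ell)$, where the sign does not depend on $\ell$.
\end{lemma}
\begin{proof}
The first family never vanishes. If~(\ref{eq:Berger}) vanishes, then $\ell^2=4b^2+16xy$. This implies that $\ell\geq4$, that $|b|<\ell/2$, and that $|x-y|<xy\leq\ell^2/16$. Therefore
\begin{equation*}
 \tfrac{15}{16}\,|q|\,\ell\leq|q|\Big(\ell-\frac1\ell\Big)\leq|b|+\frac{|x-y|}\ell<\tfrac9{16}\,\ell .
\end{equation*}
As $q$ is an integer, we get $q=0$. Hence $j=k-1$ and $x,y\geq k$. If $(x,y)\neq(k,k)$, then $\ell^2\geq16k(k+1)>(n+1)^2$. For $x=y=k$ the branch that vanishes is $(-1)^j(\frac\ell2-2k)$.
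\end{proof}

Fix a smooth function $\ell:\R\to[1,n+1]$ with $\ell(s)=1$ for $s\leq0$, $\ell(s)=n+1$ for $s\geq1$, and $\ell'>0$ on $(0,1)$. For $\varepsilon>0$ let $Z$ be the cylinder $\R\times\bS^{n-1}$ with the metric
\begin{equation*}
 g_Z=dt^2+h_{\ell(\varepsilon t)} .
\end{equation*}
Both of its ends are invertible.

\begin{proposition}\label{prop:cylinder}
For small $\varepsilon$ and for one of the two orientations, $Z$ has a nonzero positive $L^2$ harmonic spinor and no nonzero negative $L^2$ harmonic spinor.
\end{proposition}
\begin{proof}
We identify spinors by parallel transport along the lines $\R\times\{\theta\}$, multiply them by the square root of the volume density, and identify the two chiralities by $c(\partial_t)$. By the formula for the Dirac operator of a generalized cylinder~\cite{BGM}, the two halves of $D$ become $\pm\partial_t+A(\varepsilon t)$. Here $A(s)$ is a smooth family of selfadjoint first-order elliptic operators on a fixed bundle, and $A(s)$ is unitarily equivalent to the Dirac operator of $h_{\ell(s)}$. Changing the sign of $A$ only exchanges the two halves, up to sign, and so does changing the orientation. We may thus assume that the small eigenvalue of $A(s)$ is $\frac12(n-\ell(s))$, and that the restriction of $D$ to negative spinors is $D^-=\partial_t+A(\varepsilon t)$.

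By Lemma~\ref{lem:crossing} the operator $A(s)$ is invertible except at the point $s_*$ where $\ell(s_*)=n$. Let $\pi(s)$ be the spectral projection of the small eigenvalue. Differentiating $A\pi=\frac12(n-\ell)\pi$ at $s_*$ and compressing by $\pi(s_*)$ gives
\begin{equation}\label{eq:crossing-form}
 \langle A'(s_*)v,v\rangle=-\tfrac12\ell'(s_*)\|v\|^2\qquad\text{for all $v\in\ker A(s_*)$}.
\end{equation}

\begin{claim*}
There is $C>0$ such that $C\|A(s)v\|^2-\langle A'(s)v,v\rangle\geq C^{-1}\|v\|^2$ for all $s\in\R$ and all smooth $v$.
\end{claim*}
\begin{proof}[Proof of the claim]
Otherwise there are $s_i\in[0,1]$ and unit vectors $v_i$ for which the inequality fails with $C=i$. By ellipticity $|\langle A'(s)v_i,v_i\rangle|\leq C'(\|A(s)v_i\|+1)$. It follows that $\|A(s_i)v_i\|\to0$, so $(v_i)$ is bounded in $H^1$. Along a subsequence $s_i\to s$, and $v_i\to v$ weakly in $H^1$ and strongly in $L^2$. Then $\|v\|=1$ and $A(s)v=0$, so that $s=s_*$. Moreover $\langle A'(s_*)v,v\rangle=\lim\langle A'(s_i)v_i,v_i\rangle\geq0$, which contradicts~(\ref{eq:crossing-form}).
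\end{proof}

Take $\varepsilon\leq C^{-1}$. For a compactly supported negative spinor $v$, an integration by parts gives
\begin{equation*}
 \|D^-v\|^2=\int_\R\Big(\|\partial_tv\|^2+\|A(\varepsilon t)v\|^2-\varepsilon\langle A'(\varepsilon t)v,v\rangle\Big)dt\geq\varepsilon C^{-1}\|v\|^2 .
\end{equation*}
Thus $D^-$ has no $L^2$ kernel. It is a Fredholm operator, and up to sign its index is the spectral flow of $A$ (see~\cite{APS,RS}). The spectral flow is $-\dim\ker A(s_*)\neq0$. Hence the adjoint of $D^-$ has a nonzero kernel.
\end{proof}

\section{Chiral Cores in Euclidean Space}\label{sec:cores}
In this section we turn $Z$ into a local deformation of the Euclidean metric. The aim is Proposition~\ref{prop:cluster}, which says that a negative spinor with small Dirac energy must be small on the deformed region.

\subsection{A single core}
Fix $Z$ as in Proposition~\ref{prop:cylinder} and a nonzero positive $L^2$ harmonic spinor $\psi_Z$. We identify $Z$ with $\R^n\setminus\{0\}$ through $z=e^t\theta$. For $|z|\leq1$ we have $g_Z=|z|^{-2}|dz|^2$. By unique continuation there is a point $z_0$ with $0<|z_0|<1$ and $\psi_Z(z_0)\neq0$. Consider the inversion
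\begin{equation*}
 x=a\,\frac{z-z_0}{|z-z_0|^2},\qquad 0<4a<\min\{|z_0|,1-|z_0|\},
\end{equation*}
composed with a reflection if this is needed to preserve the orientation. It identifies $Z\setminus\{z_0\}$ with $\R^n$ minus two points of the ball $\{|x|<\frac14\}$. On $\{|x|\geq\frac14\}$ the metric $g_Z$ is conformal to $|dx|^2$. Choose a smooth function $\varrho>0$ such that $\varrho=1$ for $|x|\leq\frac14$ and $\varrho^2g_Z=|dx|^2$ for $|x|\geq\frac12$. Near infinity $\varrho$ is comparable to $|x|^2$.

\begin{definition}
We denote by $Y$ the twice punctured space $\R^n$ with the metric $\varrho^2g_Z$, and we set $Y_R=\{x\in Y;\ |x|\leq R\}$. The subset $\cC=Y_1$ is called the core.
\end{definition}

The core is the union of a compact set and two invertible ends, with cross-sections $h_1$ and $h_{n+1}$. Its scalar curvature is bounded. On $\{|x|\geq\frac12\}$ we regard spinors as functions with values in $\Delta$. By conformal covariance~\cite{Hi}, multiplication by $\varrho^{-(n-1)/2}$ maps the harmonic spinors of $Z\setminus\{z_0\}$ bijectively onto those of $Y$.

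\begin{lemma}\label{lem:expansion}
Let $\varphi$ be a harmonic spinor on $\{|x|\geq1\}$. If $\varphi$ is bounded or $\nabla\varphi\in L^2$, then there are $\varphi_\infty$ and $w$ in $\Delta$ such that
\begin{equation*}
 \varphi(x)=\varphi_\infty+|x|^{-n}c(x)w+O(|x|^{-n}).
\end{equation*}
\end{lemma}
\begin{proof}
The components of $\varphi$ are harmonic functions. Either assumption excludes growing terms from their expansions in spherical harmonics. Thus
\begin{equation*}
 \varphi=\varphi_\infty+|x|^{2-n}u+|x|^{-n}u(x)+O(|x|^{-n}),\qquad u(x)=\sum x_ju_j,
\end{equation*}
with $u,u_j\in\Delta$, and $D$ annihilates each homogeneous term. For the second term this gives $u=0$. For the third it gives $nc(x)u(x)=|x|^2\sum c(e_j)u_j$. Hence $u(x)=c(x)w$ with $w=-\frac1n\sum c(e_j)u_j$.
\end{proof}

The positive harmonic spinor $\psi=\varrho^{-(n-1)/2}\psi_Z$ is square-integrable on $\cC$. Its norm is comparable to $|x|^{1-n}$ at infinity, because $\psi_Z(z_0)\neq0$. After multiplying it by a constant we therefore have
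\begin{equation}\label{eq:psi}
 \psi(x)=|x|^{-n}c(x)w+O(|x|^{-n}),\qquad w\in\Delta^-,\quad|w|=1 .
\end{equation}
From now on $w$ stands for this vector. Let $\cH$ be the space of negative harmonic spinors $\varphi$ on $Y$ such that $\varphi\in L^2(\cC)$ and $\nabla\varphi\in L^2(Y\setminus\cC)$.

\begin{lemma}\label{lem:H}
There is a constant $C_0>0$ such that every $\varphi\in\cH$ satisfies
\begin{equation*}
 \langle\varphi_\infty,w\rangle=0\qquad\text{and}\qquad\int_\cC|\varphi|^2\leq\tfrac12C_0|\varphi_\infty|^2 .
\end{equation*}
\end{lemma}
\begin{proof}
We apply Green's formula to $\varphi$ and $\psi$ on $Y_R$. The cylindrical ends contribute nothing, since both spinors are square-integrable there. Hence
\begin{equation*}
 0=\int_{|x|=R}\big\langle\varphi,c(x/R)\psi\big\rangle .
\end{equation*}
By~(\ref{eq:psi}) the right-hand side tends to $-\operatorname{vol}(\bS^{n-1})\langle\varphi_\infty,w\rangle$ as $R\to\infty$. This is the first assertion.

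If $\varphi_\infty=0$, then $\varphi=O(|x|^{1-n})$ by Lemma~\ref{lem:expansion}. The harmonic spinor $\varrho^{(n-1)/2}\varphi$ on $Z\setminus\{z_0\}$ is then bounded near $z_0$, so its singularity is removable. It is a negative $L^2$ harmonic spinor on $Z$, and it vanishes by Proposition~\ref{prop:cylinder}. Thus $\varphi\mapsto\varphi_\infty$ embeds $\cH$ in the finite-dimensional space $\Delta^-$, which gives the second assertion.
\end{proof}

For $R\geq2$ let $\av_R(\varphi)\in\Delta$ be the mean value of $\varphi$ over the annulus $\{R/2\leq|x|\leq R\}$. The Poincar\'e inequality on dyadic annuli, followed by the summation of a geometric series, gives
\begin{equation}\label{eq:dyadic}
 |\av_\rho(\varphi)-\av_R(\varphi)|^2\leq C\rho^{2-n}\int_{Y_R}|\nabla\varphi|^2,\qquad2\leq\rho\leq R,
\end{equation}
where $C$ depends only on $n$.

\begin{lemma}\label{lem:core}
Let $\eta>0$. If $R$ is large enough, then every smooth negative spinor $\varphi$ on $Y_R$ that vanishes near the punctures satisfies
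\begin{equation}\label{eq:core}
 \int_\cC|\varphi|^2+\eta^{-1}|\langle\av_R(\varphi),w\rangle|^2\leq C_0|\av_R(\varphi)|^2+R\int_{Y_R}|D\varphi|^2+\eta\int_{Y_R}|\nabla\varphi|^2 .
\end{equation}
No condition is imposed on $\varphi$ along $\{|x|=R\}$.
\end{lemma}
\begin{proof}
If not, there are $R_i\to\infty$ and spinors $\varphi_i$ on $Y_{R_i}$ for which the left-hand side equals $1$ and the right-hand side is less than $1$. Then $\|D\varphi_i\|\to0$, and both $\|\nabla\varphi_i\|$ and $\|\varphi_i\|_{L^2(\cC)}$ are bounded. So the sequence is bounded in $H^1$ on compact sets. Along a subsequence, $\varphi_i$ converges to some $\varphi\in\cH$, weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$, and $\av_{R_i}(\varphi_i)$ converges to some $v$ with $C_0|v|^2\leq1$.

Let $\beta$ be a cut-off function that is supported in the two cylindrical ends and equals $1$ far out on them. Applying~(\ref{eq:end}) to $\beta(\varphi_i-\varphi_j)$ shows that $(\beta\varphi_i)$ is a Cauchy sequence in $L^2$. Hence $\varphi_i\to\varphi$ in $L^2(\cC)$. Next, (\ref{eq:dyadic}) gives $|\av_\rho(\varphi)-v|^2\leq C\eta^{-1}\rho^{2-n}$ for all $\rho\geq2$, and so $v=\varphi_\infty$. Passing to the limit and using Lemma~\ref{lem:H}, we get
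\begin{equation*}
 1=\int_\cC|\varphi|^2+\eta^{-1}|\langle v,w\rangle|^2\leq\tfrac12C_0|v|^2\leq\tfrac12,
\end{equation*}
which is absurd.
\end{proof}

\subsection{Clusters}
One core controls only one component of the mean value. We control all of them by using several rotated cores. The representation of $\operatorname{Spin}(n)$ on $\Delta^-$ is irreducible, so the orbit of $w$ contains a basis $w_1,\dots,w_\nu$ of $\Delta^-$. Rotating $Y$ accordingly, we obtain cores $\cC_1,\dots,\cC_\nu$ for which Lemma~\ref{lem:core} holds with $w_i$ in place of $w$.

\begin{definition}
The cluster of spacing $R\geq2$ is obtained from the Euclidean ball of radius $R_1=(3\nu+1)R$ about the origin by replacing, for $i=1,\dots,\nu$, the unit ball about the point $3iRe_1$ with $\cC_i$.
\end{definition}

We set $\kappa=1+\frac14\sup_\cC|\scal|$.

\begin{proposition}\label{prop:cluster}
The spacing $R$ can be chosen so that every smooth negative spinor $\varphi$ on the cluster that vanishes near the punctures satisfies
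\begin{equation}\label{eq:cluster}
 \kappa\sum_{i=1}^\nu\int_{\cC_i}|\varphi|^2\leq\kappa R\int|D\varphi|^2+\frac12\int|\nabla\varphi|^2,
\end{equation}
where the last two integrals are taken over the cluster.
\end{proposition}
\begin{proof}
The balls of radius $R$ about the points $3iRe_1$ are disjoint. Let $\av_i$ be the mean value of $\varphi$ over the outer half $\{R/2\leq|x-3iRe_1|\leq R\}$ of the $i$-th ball. If we remove the inner halves from the cluster, we are left with a flat connected domain, which is a fixed domain dilated by $R$. Its Poincar\'e inequality gives $|\av_i-\av_j|^2\leq CR^{2-n}\int|\nabla\varphi|^2$. As the vectors $w_i$ form a basis, there is a constant $C_1$ independent of $R$ such that
\begin{equation}\label{eq:means}
 \sum_i|\av_i|^2\leq C_1\sum_i|\langle\av_i,w_i\rangle|^2+C_1R^{2-n}\int|\nabla\varphi|^2 .
\end{equation}
Choose $\eta$ such that $\eta^{-1}\geq C_0C_1$ and $\kappa\eta\leq\frac14$. For large $R$ we add the inequalities~(\ref{eq:core}) of the $\nu$ cores and insert~(\ref{eq:means}). The result is
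\begin{equation*}
 \sum_i\int_{\cC_i}|\varphi|^2\leq R\int|D\varphi|^2+\big(\eta+C_0C_1R^{2-n}\big)\int|\nabla\varphi|^2 .
\end{equation*}
It remains to take $R$ so large that $\kappa C_0C_1R^{2-n}\leq\frac14$.
\end{proof}

We fix such a cluster for the rest of the paper. Constants that depend on it are regarded as depending only on $n$.

\section{Lower Bounds for Negative Spinors}\label{sec:punctured}
We now fill a given manifold with small clusters. Let $(M,g_0)$ be a complete spin manifold of dimension $n=4k$, and let $r_0$ be a positive continuous function on $M$. Let $\vartheta>0$ be a small number depending only on $n$. It will be fixed in the proof of Proposition~\ref{prop:lower}.

We first choose a length scale. It is a function $r:M\to(0,\infty)$ with the following properties.
\begin{itemize}
\item We have $r\leq r_0$, and $r$ is Lipschitz with constant $(100R_1)^{-1}$.
\item For each $x\in M$ the map $\xi\mapsto\exp_x(r(x)\xi)$ embeds the ball of radius $20R_1$ of $T_xM$ in $M$. The pullback of $r(x)^{-2}g_0$ by this map is $\vartheta$-close in $C^2$ to the Euclidean metric.
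\end{itemize}
The second property holds for all sufficiently small values of $r(x)$, locally uniformly in $x$. So it holds as soon as $r\leq\tilde r$, for a suitable positive continuous function $\tilde r\leq r_0$. We may then take $r(x)=\inf_y\{\tilde r(y)+d(x,y)/(100R_1)\}$.

Let $(x_j)$ be a maximal family of points such that the balls $B_j=B(x_j,2R_1r_j)$ are disjoint, where $r_j=r(x_j)$. Set $B_j^*=B(x_j,6R_1r_j)$. On $B_j^*$ we have $\frac12r_j\leq r\leq2r_j$. By maximality every point $x$ satisfies $d(x,x_j)<2R_1(r(x)+r_j)$ for some $j$. This forces $r(x)\leq2r_j$, so the balls $B_j^*$ cover $M$. If $x\in B_j^*$, then $B_j\subset B(x,16R_1r(x))$. Comparing volumes shows that the multiplicity of this covering is bounded in terms of $n$. The family is locally finite, since $r$ is Lipschitz and positive.

In each $B_j$ we use oriented normal coordinates divided by $r_j$. With a fixed cut-off function we interpolate between $g_0$ and the flat metric of these coordinates, so that the metric becomes flat on the ball of radius $R_1r_j$. We replace that ball with the cluster, rescaled by $r_j$. We obtain a metric $g_X$ on
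\begin{equation*}
 X=M\setminus\cP,
\end{equation*}
where $\cP$ is a closed discrete set of punctures. We equip $X$ with the spin structure of $M$. Outside the cores we have $|\scal|\leq C\vartheta r^{-2}$. If $\vartheta$ is small, then $\frac12g_0\leq g_X\leq2g_0$ outside the inner parts $\{|x|\leq\frac12\}$ of the cores.

\begin{proposition}\label{prop:lower}
There are $\vartheta>0$ and $\delta_1>0$, depending only on $n$, such that
\begin{equation*}
 \delta_1\|r^{-1}\varphi\|\leq\|D\varphi\|
\end{equation*}
for every smooth compactly supported negative spinor $\varphi$ on $X$.
\end{proposition}
\begin{proof}
In this proof $C$ denotes constants that depend on $n$ but not on $\vartheta$. Let $\cC^{(j)}$ be the union of the cores in $B_j$, and set
\begin{equation*}
 I_D=\int_X|D\varphi|^2,\qquad I_\nabla=\int_X|\nabla\varphi|^2,\qquad I_\cC=\sum_jr_j^{-2}\int_{\cC^{(j)}}|\varphi|^2,\qquad I=\int_Xr^{-2}|\varphi|^2 .
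\end{equation*}
The Lichnerowicz formula gives $I_\nabla\leq I_D+\kappa I_\cC+C\vartheta I$. Rescaling~(\ref{eq:cluster}) and summing over the clusters gives $\kappa I_\cC\leq CI_D+\frac12I_\nabla$. These two inequalities imply that
\begin{equation}\label{eq:energy}
 I_\nabla+I_\cC\leq C(I_D+\vartheta I).
\end{equation}

Let $\beta:M\to[0,1]$ equal $1$ outside the cores and $0$ on their inner parts, with $|d\beta|\leq Cr_j^{-1}$ on $\cC^{(j)}$. Then $u=\beta|\varphi|$ is a Lipschitz function on $M$. By Kato's inequality, $\int|du|^2\leq C(I_\nabla+I_\cC)$. The ball $B_j^*$ is nearly Euclidean for $g_0$, and $u$ vanishes on a ball inside it whose radius is comparable to $r_j$. The Poincar\'e inequality for $g_0$ therefore gives
\begin{equation*}
 r_j^{-2}\int_{B_j^*}u^2\leq C\int_{B_j^*}|du|^2 .
\end{equation*}
The metrics $g_0$ and $g_X$ are comparable on the support of $u$. Summing over $j$ and adding the contribution of the cores, we get $I\leq C(I_\nabla+I_\cC)$. With~(\ref{eq:energy}) this gives $I\leq C(I_D+\vartheta I)$. We fix $\vartheta$ so that $C\vartheta\leq\frac12$.
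\end{proof}

An approximate eigenspinor for a nonzero eigenvalue is divided almost equally between the two chiralities. A lower bound on one chirality is therefore enough to rule it out.

\begin{corollary}\label{cor:X}
Let $\lambda\in\R$ and $\varphi\in C_c^\infty(X,S)$. If $3|\lambda|r\leq\delta_1$ on the support of $\varphi$, then
\begin{equation*}
 \|(D-\lambda)\varphi\|\geq\tfrac12|\lambda|\,\|\varphi\| .
\end{equation*}
\end{corollary}
\begin{proof}
Suppose that $\|\varphi\|=1$ and $\|(D-\lambda)\varphi\|<\frac12|\lambda|$. Then $\|D\varphi\|\leq\frac32|\lambda|$. By Proposition~\ref{prop:lower} the negative part of $\varphi$ satisfies
\begin{equation*}
 3|\lambda|\,\|\varphi^-\|\leq\|D\varphi^-\|\leq\|D\varphi\|,
\end{equation*}
and so $\|\varphi^-\|\leq\frac12$. As $\gamma D$ is skew-symmetric, we obtain
\begin{equation*}
 \|(D-\lambda)\varphi\|\geq\big|\operatorname{Re}\langle(D-\lambda)\varphi,\gamma\varphi\rangle\big|=|\lambda|\big(1-2\|\varphi^-\|^2\big)\geq\tfrac12|\lambda|,
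\end{equation*}
contrary to our assumption.
\end{proof}

\begin{remark}\label{rem:cover}
The balls $B_j^*$ are contractible, so they lift isometrically to any covering of $M$. The lifts cover it with the same multiplicity. Hence Proposition~\ref{prop:lower} and Corollary~\ref{cor:X} hold, with the same proofs and the same constant, on the preimage of $X$ in any covering.
\end{remark}

\section{Caps with Prescribed Eigenvalues}\label{sec:caps}
It remains to close up the ends of $X$. Each puncture $p\in\cP$ corresponds to an end isometric to $([0,\infty)\times\bS^{n-1},dt^2+r_p^2h)$. Here $h$ is $h_1$ or $h_{n+1}$, and $r_p=r_j$ if $p\in B_j$. The union of this end with $p$ is a closed disc in $M$, on which $\zeta=e^{-t/r_p}\theta$ is a smooth coordinate.

\begin{definition}
A cap at $p$ with collar length $T\geq r_p$ is this disc equipped with a smooth Riemannian metric that agrees with $g_X$ on the collar $\{0\leq t\leq T\}$.
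\end{definition}

We shall use the following two results, stated for $n=4k$.

\begin{proposition}[Dahl~{\cite[Theorem~3]{Da}}]\label{prop:Dahl}
Let $0<\mu<\Lambda$. There is a metric on $\bS^n$ whose nonzero Dirac eigenvalues in $(-\Lambda,\Lambda)$ are exactly $\mu$ and $-\mu$.
\end{proposition}

\begin{proposition}[B\"ar--Dahl~{\cite[Theorem~1.2 and Remark~1.3]{BD}}]\label{prop:BD}
Let $N_1$ and $N_2$ be closed Riemannian spin $n$-manifolds, let $\varepsilon>0$, and let $\Lambda>0$ be such that $\pm\Lambda$ are not Dirac eigenvalues of $N_1\sqcup N_2$. There is a metric on $N_1\#N_2$ whose Dirac eigenvalues in $(-\Lambda,\Lambda)$, counted with multiplicity, correspond bijectively to those of $N_1\sqcup N_2$ and differ from them by less than $\varepsilon$. This metric can be chosen to agree with the given ones outside arbitrarily small neighborhoods of the two points at which the connected sum is taken.
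\end{proposition}

\begin{lemma}\label{lem:cap}
There is $\delta_2>0$, depending only on $n$, with the following property. Let $p\in\cP$, $\tau>0$ and $0<\mu\leq\delta_2/r_p$. Then there is a cap at $p$ with collar length $T\geq2/\tau$ such that the following hold.
\begin{enumerate}
\item If $|\lambda|\leq\delta_2/r_p$, then every smooth spinor $\varphi$ supported in the interior of the cap satisfies
\begin{equation*}
 \|(D-\lambda)\varphi\|\geq\big(\dist(\lambda,\{0,\mu,-\mu\})-\tau\big)\|\varphi\| .
\end{equation*}
\item For each sign there is a smooth spinor $\varphi\neq0$, supported in the interior of the cap, with $\|(D\mp\mu)\varphi\|\leq\tau\|\varphi\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The statement is invariant under scaling, so we may assume that $r_p=1$. For each of the two metrics $h$ we fix a complete manifold $\Omega$ that consists of a closed disc $\Omega_0$ and the end $([0,\infty)\times\bS^{n-1},dt^2+h)$, attached in the standard way. As $0\notin\Spe D_\Omega$, there is $\delta_2>0$ such that $\Sp D_\Omega\cap(-4\delta_2,4\delta_2)\subset\{0\}$ in both cases. Thus
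\begin{equation}\label{eq:Omega}
 \dist(\lambda,\Sp D_\Omega)\geq\min\{|\lambda|,\delta_2\}\qquad\text{for $|\lambda|\leq3\delta_2$}.
\end{equation}

Set $\varepsilon=\frac14\min\{\tau,\mu,1\}$ and $T=2/\varepsilon$. Let $N$ be the closed manifold obtained by joining two copies $\Omega_0$ and $\Omega_0'$ of the disc by a cylinder of length $T$. Let $\alpha$ be a function of the cylinder coordinate that increases from $0$ near $\Omega_0$ to $\frac\pi2$ near $\Omega_0'$, with $|\alpha'|\leq\varepsilon$. Set $\chi_1=\cos\alpha$ and $\chi_2=\sin\alpha$, extended by constants over the discs. Then $\chi_1^2+\chi_2^2=1$ and $|d\chi_1|^2+|d\chi_2|^2\leq\varepsilon^2$. The support of each $\chi_i$ embeds isometrically in $\Omega$. By Lemma~\ref{lem:IMS} and~(\ref{eq:Omega}), each eigenvalue $\lambda\in[-3\delta_2,3\delta_2]$ of $D_N$ satisfies $\min\{|\lambda|,\delta_2\}\leq\varepsilon$. Since $\varepsilon<\delta_2$, this means that $|\lambda|\leq\varepsilon$.

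We take the sphere given by Proposition~\ref{prop:Dahl} for $\Lambda=3\delta_2$ and attach it to $N$ at an interior point of $\Omega_0$, using Proposition~\ref{prop:BD} with $\Lambda=2\delta_2$. Let $N'$ be the resulting manifold. Its metric is unchanged on the cylinder and on $\Omega_0'$. All its Dirac eigenvalues in $(-2\delta_2,2\delta_2)$ are within $2\varepsilon$ of $\{0,\pm\mu\}$, and one of them is within $\varepsilon$ of $\mu$. The complement of the interior of $\Omega_0'$ in $N'$ is the connected sum of a disc with the standard sphere. It is thus a disc with a standard collar of length $T$, and we take it as our cap.

Let $|\lambda|\leq\delta_2$. The eigenvalues of $N'$ outside $(-2\delta_2,2\delta_2)$ are at distance at least $|\lambda|$ from $\lambda$. So (1) follows from~(\ref{eq:dist}) applied to $N'$.

To prove (2), let $\varphi_0$ be a unit eigenspinor on $N'$ whose eigenvalue is within $\varepsilon$ of $\mu$. Then $\|(D-\mu)(\chi_i\varphi_0)\|\leq2\varepsilon$ for $i=1,2$. The spinor $\chi_2\varphi_0$ can be viewed as a spinor on $\Omega$, and~(\ref{eq:Omega}) gives $\mu\|\chi_2\varphi_0\|\leq2\varepsilon$. Hence $\|\chi_2\varphi_0\|\leq\frac12$ and $\|\chi_1\varphi_0\|\geq\frac12$. The spinor $\varphi=\chi_1\varphi_0$ satisfies $\|(D-\mu)\varphi\|\leq4\varepsilon\|\varphi\|\leq\tau\|\varphi\|$. For the other sign we use $\gamma\varphi$.
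\end{proof}

We have no control on the metric deep inside a cap. The next lemma shows that this does not affect the size of the manifold.

\begin{lemma}\label{lem:large}
There is a constant $c_0>0$, depending only on $n$, with the following property. Let $g$ be a metric on $M$ obtained from $g_X$ by choosing a cap at each puncture. Then there is a diffeomorphism $\Phi$ of $M$, supported in the caps and isotopic to the identity, such that $\Phi_*g\geq c_0g_0$.
\end{lemma}
\begin{proof}
The cluster without its ends is compact, so $g_0\leq Cg$ outside the caps. In a cap we rescale so that $r_p=1$. Then $g_0\leq C|d\zeta|^2$ on the cap, and $g\geq dt^2+h_1$ on $\{0\leq t\leq1\}$. Let $\sigma>0$ be small, and set $\Phi(e^{-t}\theta)=\rho(t)\theta$. Here $\rho$ is smooth with $-2\leq\rho'<0$, it equals $e^{-t}$ near $t=0$, and it equals $\sigma e^{-t}$ for $t\geq1$. For $t\leq1$ we have
\begin{equation*}
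 \Phi^*|d\zeta|^2=\rho'(t)^2dt^2+\rho(t)^2h_1\leq4g .
\end{equation*}
On the remaining compact disc we have $\Phi^*|d\zeta|^2=\sigma^2|d\zeta|^2\leq g$, provided that $\sigma$ is small enough for this cap. Thus $\Phi^*g_0\leq4Cg$ everywhere.
\end{proof}

\section{Gaps in the Dirac Spectrum. Main Results}\label{sec:main}
We are ready to prove the two main theorems. The first one covers the dimensions that are not divisible by $4$.

\begin{theorem}\label{thm:gap}
Let $(M^n,g)$ be a complete spin manifold, let $W$ be a coefficient bundle, and let $f:M\to\bS^n$ be a smooth map that is constant outside a compact set. Assume one of the following.
\begin{enumerate}
\item[(i)] $n$ is odd and $\deg f\neq0$.
\item[(ii)] $n\equiv2\pmod4$, the degree of $f$ is odd, and $W$ is real of odd rank (for instance, trivial of rank one).
\end{enumerate}
Then
\begin{equation}\label{eq:gap}
 \dist(\lambda,\Sp D_W)\leq\frac n2\Lip f\qquad\text{for all $\lambda\in\R$}.
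\end{equation}
If $M$ is closed and equality holds for some $\lambda$, then $(M,g)$ is a round sphere of radius $(\Lip f)^{-1}$.
\end{theorem}
\begin{proof}
After a rotation of the sphere we may assume that $f=o$ outside a compact set. The inequality then follows from Proposition~\ref{prop:filling} with $K=0$ and from~(\ref{eq:comm}).

Suppose that $M$ is closed and that equality holds at $\lambda$. By~(\ref{eq:filling}) the parameter $t$ must be $\frac12$, so there is $\varphi\neq0$ with $\cD_{1/2}\varphi=\lambda\varphi$. Using~(\ref{eq:comm}) we get
\begin{equation*}
 \frac n2\Lip f\,\|\varphi\|\leq\|(\cD-\lambda)\varphi\|=\frac12\big\|[\cD,U]\varphi\big\|\leq\frac12\big\||df|_1\varphi\big\| .
\end{equation*}
Hence $|df|_1=n\Lip f$ wherever $\varphi\neq0$. As $\cD_{1/2}$ is a coupled Dirac operator, this set is dense by unique continuation. So all singular values of $df$ equal $\Lip f$ at every point. Thus $f$ is a local homothety, and hence a covering map. It is a diffeomorphism because $\bS^n$ is simply connected.
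\end{proof}

\begin{remark}
On the unit sphere the Dirac eigenvalues closest to the origin are $\pm\frac n2$, so the constant in~(\ref{eq:gap}) cannot be improved. The new case of the theorem is (ii). Case (i) combines the known arguments of~\cite{VW,At,Ro:part,Ba:rad}, and we include it in order to have the complete picture.
\end{remark}

The second theorem shows that in the remaining dimensions the size of the metric places no restriction on the spectrum away from $0$.

\begin{theorem}\label{thm:flexible}
Let $(M,g_0)$ be a complete spin manifold of dimension $n=4k\geq4$. Let $F\subset\R$ be a closed set such that $F=-F$ and $0\in F$, and let $\varepsilon$ and $L$ be positive numbers. Then there is a smooth metric $g\geq g_0$ with the following properties.
\begin{enumerate}
\item Let $\widehat D$ be the Dirac operator of any covering of $(M,g)$, the trivial covering included, with the lifted metric and spin structure. Then every point of $\Sp\widehat D\cap[-L,L]$ is within distance $\varepsilon$ of $F$, and every point of $F\cap[-L,L]$ is within distance $\varepsilon$ of $\Sp\widehat D$.
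\item If $M$ is noncompact, then $\Spe D_g=F$.
\end{enumerate}
\end{theorem}
\begin{proof}
We carry out the construction of Section~\ref{sec:punctured} with $c_0^{-1}g_0$ in place of $g_0$. By Lemma~\ref{lem:large}, any choice of caps then gives a metric that is larger than $g_0$ after a diffeomorphism isotopic to the identity. In particular, this metric is complete. The diffeomorphism lifts to all coverings and does not change their spectra, so we may ignore it.

Assume that $\varepsilon\leq1$, and set $\delta=\min\{\frac13\delta_1,\frac12\delta_2\}$. Choose $\mu_1,\dots,\mu_s$ in $(0,L+1]$, each within $\frac\varepsilon4$ of $F$, such that every point of $F\cap[0,L]$ is within $\frac\varepsilon2$ of one of them. Choose the function $r_0\leq\delta/(L+1)$ so small that $\cP$ has at least $s$ points. If $M$ is noncompact, we also require that $r_0\to0$ at infinity.

Enumerate the punctures as $p_1,p_2,\dots$. If $M$ is noncompact, there are infinitely many of them and $r_{p_i}\to0$. Set $\tau_i=\frac\varepsilon4$ for $i\leq s$ and $\tau_i=\frac\varepsilon{4i}$ for $i>s$. Extend $\mu_1,\dots,\mu_s$ to a family $(\mu_i)$ such that
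\begin{equation*}
 0<\mu_i\leq\delta_2/r_{p_i}\qquad\text{and}\qquad\dist(\mu_i,F)\leq\tau_i\qquad\text{for all $i$}.
\end{equation*}
This is possible because $0\in F$. In the noncompact case $\delta_2/r_{p_i}\to\infty$, so we can arrange that every point of $F\cap[0,\infty)$ is the limit of a subsequence of $(\mu_i)$. Let $g$ be the metric obtained by placing at each $p_i$ the cap given by Lemma~\ref{lem:cap} for $\mu_i$ and $\tau_i$.

\begin{claim*}
Let $\lambda\notin F$ and $d=\dist(\lambda,F)$. Let $\varphi$ be a smooth compactly supported spinor on a covering of $M$. Suppose that $|\lambda|r\leq\delta$ on the support of $\varphi$, and that $\tau_i\leq\frac14d$ whenever a lift of the $i$-th cap meets this support. Then $\|(\widehat D-\lambda)\varphi\|\geq\frac14d\,\|\varphi\|$.
\end{claim*}
\begin{proof}[Proof of the claim]
Let $a$ run over the lifts of the caps, and write $\mu_a$ and $\tau_a$ for their parameters. The collar of the cap $a$ has length at least $2/\tau_a$. As in the proof of Lemma~\ref{lem:cap}, there are functions $\chi_a$ supported in the interiors of the caps and a function $\chi_0$ such that $\chi_0^2+\sum\chi_a^2=1$. The function $\chi_0$ equals $1$ outside the caps and vanishes beyond the collars, and $|d\chi_0|^2+|d\chi_a|^2\leq\tau_a^2$ on the cap $a$.

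The spinor $\chi_0\varphi$ can be viewed as a spinor on the preimage of $X$. Since $0\in F$ we have $|\lambda|\geq d$. Corollary~\ref{cor:X} and Remark~\ref{rem:cover} give
\begin{equation*}
 \|(\widehat D-\lambda)(\chi_0\varphi)\|\geq\tfrac12d\,\|\chi_0\varphi\| .
\end{equation*}
If the cap $a$ over the puncture $p$ meets the support of $\varphi$, then $|\lambda|r_p\leq2\delta\leq\delta_2$. Moreover $\dist(\lambda,\{0,\pm\mu_a\})\geq d-\tau_a$, because $F$ is symmetric. Lemma~\ref{lem:cap}(1) gives
\begin{equation*}
 \|(\widehat D-\lambda)(\chi_a\varphi)\|\geq(d-2\tau_a)\|\chi_a\varphi\|\geq\tfrac12d\,\|\chi_a\varphi\| .
\end{equation*}
By Lemma~\ref{lem:IMS} we obtain $\|(\widehat D-\lambda)\varphi\|^2\geq(\frac14-\frac1{16})d^2\|\varphi\|^2$, which is more than we need.
\end{proof}

If $|\lambda|\leq L$ and $\dist(\lambda,F)\geq\varepsilon$, then the claim applies to all $\varphi$, and so $\lambda\notin\Sp\widehat D$. The caps are discs, so the spinors of Lemma~\ref{lem:cap}(2) lift to compactly supported spinors on any covering. They show that $\dist(\pm\mu_i,\Sp\widehat D)\leq\frac\varepsilon4$. This proves (1).

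Let $M$ be noncompact. For any $\lambda\notin F$ the claim applies to all spinors on $M$ that are supported outside a large compact set, since $r\to0$ at infinity and $\tau_i\to0$. Thus $\Spe D_g\subset F$. Conversely, each $\lambda\in F$ is the limit of a subsequence of $(\mu_i)$ or of $(-\mu_i)$. The corresponding spinors of Lemma~\ref{lem:cap}(2) have supports that leave every compact set, and $\|(D-\lambda)\varphi\|/\|\varphi\|$ tends to $0$ along them. Thus $F\subset\Spe D_g$, and (2) follows.
\end{proof}

\section{Gaps in the Dirac Spectrum. Geometric Applications}\label{sec:applications}
We finish with the consequences of Theorem~\ref{thm:gap} and Theorem~\ref{thm:flexible} for closed manifolds, periodic metrics and large metrics on $\R^n$. We also check that the parity assumptions are necessary.

\subsection{Closed manifolds}
The following statement answers the question raised in the introduction.

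\begin{theorem}\label{thm:closed}
Let $(M^n,g_0)$ be a closed spin manifold. The following are equivalent.
\begin{enumerate}
\item There is $C>0$ such that, for every metric $g\geq g_0$, every closed interval of length $C$ contains an eigenvalue of $D_g$.
\item The dimension $n$ is not divisible by $4$.
\end{enumerate}
\end{theorem}
\begin{proof}
Collapsing the complement of a ball gives a smooth map $f:M\to\bS^n$ of degree one. Its Lipschitz constant for any $g\geq g_0$ is at most its Lipschitz constant for $g_0$. So (2) implies (1) by Theorem~\ref{thm:gap}. If $4$ divides $n$, then Theorem~\ref{thm:flexible} with $F=\{0\}$ gives, for any $L>1$, a metric $g\geq g_0$ with no eigenvalue in $(1,L]$.
\end{proof}

In odd dimensions Vafa and Witten also bound from below the number of eigenvalues in any long interval (see~\cite{VW,At,Gr}). This holds in dimension $4k+2$ as well, even though our invariant takes only two values.

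\begin{theorem}\label{thm:count}
Let $(M,g_0)$ be a closed spin manifold of dimension $n\equiv2\pmod4$. There are positive constants $c$ and $L_0$ with the following property. For every metric $g\geq g_0$ and every real coefficient bundle $W$ of odd rank, each interval of length $L\geq L_0$ contains at least $cL^n$ eigenvalues of $D_W$, counted with multiplicity.
\end{theorem}
\begin{proof}
Set $a=L/4$. If $L$ is large, then $(M,g_0)$ contains $N\geq c'L^n$ disjoint balls $O_1,\dots,O_N$ of radius $C/L$, and there are smooth maps $f_j:M\to\bS^n$ of degree one with $f_j=o$ outside $O_j$ and $n\Lip f_j\leq a$. The constants depend only on $g_0$, and the last inequality persists for all $g\geq g_0$.

The spectrum is symmetric, so we may assume that the given interval contains $I=(\lambda-a,\lambda+a)$ for some $\lambda\geq a$. Let $N_I$ be the number of eigenvalues in $I$. Let $\phi$ be an odd real function that vanishes outside $I\cup(-I)$ and is such that $x+\phi(x)$ is an endpoint of $I$ nearest to $x$, for all $x\in I$. The operator $K=\phi(D_W)$ commutes with $J$ and anticommutes with $\gamma$, and $D_W+K$ has no spectrum in $I$.

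As $|\phi|\leq a$, the square of the Hilbert--Schmidt norm of $K$ is at most $2N_Ia^2$. The balls are disjoint, so there is an index $j$ with $\|1_{O_j}K\|\leq a\sqrt{2N_I/N}$. Let $U$ be the unitary operator associated with $f_j$. The difference $U-U_\infty$ has norm at most $2$ and is supported in $O_j$, while $U_\infty$ commutes with $K\otimes1$. Hence $\|[K\otimes1,U]\|\leq4a\sqrt{2N_I/N}$. Proposition~\ref{prop:filling} and~(\ref{eq:comm}) now give
\begin{equation*}
 a\leq\dist\big(\lambda,\Sp(D_W+K)\big)\leq\tfrac12a+2a\sqrt{2N_I/N}.
\end{equation*}
This means that $N_I\geq N/32$.
\end{proof}

\subsection{Periodic metrics}
On a sufficiently large noncompact manifold the right-hand side of~(\ref{eq:gap}) can be made arbitrarily small.

\begin{corollary}\label{cor:hypereuclidean}
Let $(M^n,g)$ be a complete spin manifold that has a smooth proper Lipschitz map to $\R^n$ of odd degree. If $4$ does not divide $n$, then $\Sp D_g=\R$.
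\end{corollary}
\begin{proof}
There are smooth maps $\R^n\to\bS^n$ of degree one that are constant outside a compact set and have arbitrarily small Lipschitz constants. We compose the given map with them and apply Theorem~\ref{thm:gap}.
\end{proof}

\begin{theorem}\label{thm:periodic}
Let $M^n$ be a closed spin manifold that admits a metric of nonpositive sectional curvature, for instance the torus $\R^n/\Z^n$. Let $\widetilde D_g$ be the Dirac operator of the universal covering of $(M,g)$.
\begin{enumerate}
\item If $4$ does not divide $n$, then $\Sp\widetilde D_g=\R$ for every metric $g$ on $M$.
\item If $4$ divides $n$, then for every $N$ there is a metric $g$ on $M$ such that $\Sp\widetilde D_g$ has at least $N$ gaps.
\end{enumerate}
\end{theorem}
\begin{proof}
For the metric of nonpositive curvature, the inverse of the exponential map is a $1$-Lipschitz diffeomorphism from the universal covering onto $\R^n$. It remains Lipschitz for the lift of any other metric on $M$, so (1) follows from Corollary~\ref{cor:hypereuclidean}. For (2) we apply Theorem~\ref{thm:flexible} with $F=\Z$, $\varepsilon=\frac14$ and $L=N$.
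\end{proof}

\subsection{Large metrics on Euclidean space}
For the metrics that dominate the Euclidean metric we can list all possible essential spectra.

\begin{theorem}\label{thm:Rn}
Let $n\geq2$ and $F\subset\R$. There is a metric $g\geq|dx|^2$ on $\R^n$ with $\Spe D_g=F$ if and only if one of the following holds.
\begin{enumerate}
\item $4$ does not divide $n$, and $F=\R$.
\item $4$ divides $n$, and $F$ is closed, is symmetric about $0$, and contains $0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first case follows from Corollary~\ref{cor:hypereuclidean}. Let $4$ divide $n$. Theorem~\ref{thm:flexible} realizes all the sets in (2), and the essential spectrum is always closed and symmetric. The fact that it contains $0$ goes back to Gromov and Lawson~\cite{GL}. Here is a proof in our notation.

Suppose that $0\notin\Spe D_g$. Then there is $\lambda>0$ outside $\Sp D_g$ such that the projection $P_0$ of Section~\ref{sec:flow} has finite rank $N$. Let $f:\R^n\to\bS^n$ be equal to $o$ outside a compact set and satisfy $\frac n2\Lip f<\dist(\lambda,\Sp D_g)$. By~(\ref{eq:comm}) we have $\lambda\notin\Sp\cD_t$ for all $t$. So $P_{1/2}$ has rank $N$ too, by Lemma~\ref{lem:compact}, and Lemma~\ref{lem:relative} gives $|\deg f|\leq2N$. This is impossible, because such maps $f$ exist with arbitrarily large degree.
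\end{proof}

\begin{remark}
The choice $F=\{0\}$ gives a metric $g\geq|dx|^2$ on $\R^{4k}$ whose Dirac operator has pure point spectrum, with $0$ as the only possible accumulation point.
\end{remark}

\subsection{The parity assumptions}\label{subsec:parity}
Let $n\equiv2\pmod4$. The two examples below show that Theorem~\ref{thm:gap} fails when the degree of $f$ or the rank of $W$ is allowed to be even.

\begin{example}
Let $\mathbb T$ be an elliptic curve and let $\mathcal A$ be a holomorphic line bundle of degree $1$ on it. Let $\pi:\Sigma\to\mathbb T$ be the double covering defined by a section of $\mathcal A^4$ with simple zeros. Then $\pi_*\mathcal O_\Sigma=\mathcal O\oplus\mathcal A^{-2}$, and the canonical bundle of $\Sigma$ is $\pi^*\mathcal A^2$. Hence $\pi^*\mathcal A$ defines a spin structure. We give $\Sigma$ any metric in its conformal class. For a flat unitary line bundle $\mathcal L$ on $\mathbb T$, the space of positive harmonic spinors with coefficients in $\pi^*\mathcal L$ is (see~\cite{Hi})
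\begin{equation*}
 H^0\big(\Sigma,\pi^*(\mathcal A\otimes\mathcal L)\big)=H^0(\mathbb T,\mathcal A\otimes\mathcal L)\oplus H^0(\mathbb T,\mathcal A^{-1}\otimes\mathcal L)\simeq\C .
\end{equation*}
The index is zero, so the kernel of $D_{\pi^*\mathcal L}$ has dimension $2$ for every $\mathcal L$. The bundles $\mathcal L$ form a compact torus, and the eigenvalues depend continuously on $\mathcal L$. Thus there is $\delta>0$ such that none of these operators has an eigenvalue in $(0,\delta)$.

Let $\widehat\Sigma$ be the $\Z^2$-covering of $\Sigma$ induced by $\C\to\mathbb T$. By Floquet theory its Dirac spectrum misses $(0,\delta)$. However, $\pi$ lifts to a proper Lipschitz map $\widehat\Sigma\to\C$ of degree $2$.

For $n=4k+2\geq6$, Theorem~\ref{thm:flexible} provides a periodic metric on $\R^{4k}$ whose Dirac spectrum misses $(\frac12\delta,\delta)$. On $\widehat\Sigma\times\R^{4k}$ the square of the Dirac operator is the sum of the squares of those of the factors. Its spectrum therefore misses $(\frac14\delta^2,\delta^2)$, although this product has a proper Lipschitz map of degree $2$ to $\R^n$.
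\end{example}

\begin{example}
On flat $\R^n$ let $\mathcal L$ be a Hermitian line bundle whose curvature is a nonzero constant multiple of the standard symplectic form. The spectrum of $D_{\mathcal L}$ is a discrete set of Landau levels. The bundle $W=\mathcal L\oplus\overline{\mathcal L}$ is real of rank $2$, and $D_W$ has the same spectrum as $D_{\mathcal L}$.
\end{example}

\end{document}
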